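\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\begin{center}
\textbf{All Limiting Distributions for the Largest Eigenvalues of Wigner Matrices}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $A=(a_{ij})\in\mathbb{R}^{n\times n}$ be symmetric with $(a_{ij})_{i\le j}$ i.i.d. Diaconu showed that if $a_{11}$ is symmetric, has variance one, and satisfies $x^4\Prob(|a_{11}|>x)\to c\in(0,\infty)$, then $\lambda_1(A)/\sqrt n$ converges to a deformed Fr\'echet distribution. This paper makes no assumption on the law of $a_{11}$ and determines exactly when $\lambda_1(A)$ has a nondegenerate limit under some affine normalization. Five families of limits occur: Tracy-Widom, deformed Fr\'echet, Gaussian, the maximum of a constant and a Fr\'echet variable, and Fr\'echet. The domain of attraction of each is described by the mean and the tail of $a_{11}$. In particular, Diaconu's limit arises if and only if the mean is nonpositive and $x^4\Prob(|a_{11}|>x)$ has a finite positive limit. The same problem is solved for $\lambda_k(A)$, for every fixed $k$. Along subsequences, by contrast, a single entry law can produce every distribution on the real line.
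\end{abstract}

\section{Introduction}

The largest eigenvalue of a Wigner matrix is very sensitive to the law of the entries. Throughout, $A=A_n=(a_{ij})_{1\le i,j\le n}$ is real symmetric, and $(a_{ij})_{i\le j}$ are independent copies of a nonconstant random variable $a$ whose law does not depend on $n$. The eigenvalues are $\lambda_1(A)\ge\dots\ge\lambda_n(A)$. Put
\[T(x)=\Prob(|a|>x),\]
and write $m$ and $s^2$ for the mean and variance of $a$ when they exist. Bai and Yin~\cite{BY} proved that $\lambda_1(A)/\sqrt n$ has a finite almost sure limit exactly when $\E[a^4]<\infty$ and $m\le0$. For $m=0$, $s=1$, Lee and Yin~\cite{LY} proved that $n^{2/3}(\lambda_1(A)/\sqrt n-2)$ converges to the Tracy-Widom law $TW_1$ of \cite{TW} if and only if $x^4T(x)\to0$. If $T$ is regularly varying with index $-\alpha$, the limit is Fr\'echet: this is due to Soshnikov~\cite{So} for $0<\alpha<2$, and to Auffinger et al.~\cite{ABP} for $2\le\alpha<4$ and $m=0$. For bounded entries with $m>0$, F\"uredi and Koml\'os~\cite{FK} found Gaussian fluctuations.

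The boundary case $x^4T(x)\to c\in(0,\infty)$, discussed heuristically by Biroli et al.~\cite{BBP}, was settled by Diaconu~\cite{D1} for symmetric $a$ with $s=1$. There the limit of $\lambda_1(A)/\sqrt n$ is the image of a Fr\'echet variable under
\[f(x)=\begin{cases}2,&0\le x\le1\\ x+\frac1x,&x\ge1\end{cases}.\]
Han~\cite{H} replaced symmetry by $m=0$, and treated the top $k$ eigenvalues as well as sparse and banded models.

These results leave two questions open: whether the list of limits is complete, and whether the hypotheses are necessary once the normalization is left free. For maxima of i.i.d. variables the answers are the theorems of Fisher and Tippett~\cite{FT} and Gnedenko~\cite{G}. This paper gives the answers for Wigner matrices.

Say that $\lambda_k(A)$ \textit{has a limiting distribution} if there are $b_n\in\mathbb{R}$ and $d_n>0$ such that $(\lambda_k(A_n)-b_n)/d_n$ converges in law to a nonconstant real random variable. Say that $a$ \textit{has positive mean} if $\E|a|<\infty$ and $m>0$. For $\alpha,c>0$, let $\zeta_1^{\alpha,c}>\zeta_2^{\alpha,c}>\dots$ be the points of a Poisson process on $(0,\infty)$ with on average $cx^{-\alpha}/2$ points above $x$. Thus $\Prob(\zeta_1^{\alpha,c}\le x)=\exp(-cx^{-\alpha}/2)$ is a Fr\'echet law. The relevant tail condition is
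\begin{equation}\tag{$C_\kappa$}
\begin{gathered}
c=\lim_{x\to\infty}x^\kappa T(x)\ \text{ exists in }[0,\infty],\text{ and}\\
\text{if }c=\infty,\text{ then }T\text{ is regularly varying with index }-\alpha\text{ for some }\alpha>0.
\end{gathered}
\end{equation}
When $c=\infty$, necessarily $\alpha\le\kappa$, and $x_n$ denotes any sequence with $n^2T(x_n)\to1$.

\begin{theorem}\label{th1}
Let $a$ be any nonconstant real random variable. Put $\kappa=2$ if $a$ has positive mean, and $\kappa=4$ otherwise. Then $\lambda_1(A)$ has a limiting distribution if and only if $(C_\kappa)$ holds. The limits are as follows.
\begin{enumerate}
\item[(i)] If $\kappa=4$ and $c=0$, then $n^{2/3}\big(\frac{\lambda_1(A)}{s\sqrt n}-2\big)\Rightarrow TW_1$.
\item[(ii)] If $\kappa=4$ and $0<c<\infty$, then $\frac{\lambda_1(A)}{s\sqrt n}\Rightarrow f(\zeta_1^{4,c}/s)$.
\item[(iii)] If $\kappa=2$ and $c=0$, then $\frac1{s_n}\big(\lambda_1(A)-nm-\frac{s_n^2}m\big)\Rightarrow N(0,2)$, where $s_n^2=\Var(a\chi_{|a|\le n})$.
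\item[(iv)] If $\kappa=2$ and $0<c<\infty$, then $\lambda_1(A)/n\Rightarrow\max(m,\zeta_1^{2,c})$.
\item[(v)] If $c=\infty$, then $\lambda_1(A)/x_n\Rightarrow\zeta_1^{\alpha,1}$.
\end{enumerate}
\end{theorem}

Some comments follow. First, Theorem~\ref{th1} turns the main result of \cite{D1} into an equivalence. Only the limits in (ii) and (iv) have an atom, and their right tails have different exponents. Hence $\lambda_1(A)$ can be normalized to converge to $f(\zeta_1^{4,c})$ if and only if $s<\infty$, $m\le0$ and $x^4T(x)\to cs^4$. Regular variation alone is not enough: if $T(x)=x^{-4}(2+\sin\log\log x)$ for large $x$ and $m=0$, no normalization works.

The main new assertion is the ``only if'' part. The five convergences were known in the special cases listed above, and (iv) follows from Diaconu~\cite{D2} when $a-m$ is symmetric. Here they are proved on their full domains, which include negative means in (i) and (ii), infinite variance in (iii), and $\alpha=4$ in (v).

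Second, the other extreme eigenvalues admit a similar classification. Let $TW_{1,k}$ be the limit law of the $k$-th largest eigenvalue of the GOE in the edge scaling.

\begin{theorem}\label{th2}
Let $a$ be any nonconstant real random variable and fix $k\ge2$. Then $\lambda_k(A)$ has a limiting distribution if and only if $(C_4)$ holds and, in case $a$ has positive mean, $c'=\lim_{x\to\infty}x^2T(x)$ exists in $[0,\infty]$. Put $k_*=k-1$ if $a$ has positive mean and $c'=0$, and $k_*=k$ otherwise. With $c$ as in $(C_4)$, the limits are as follows.
\begin{enumerate}
\item[(i)] If $c=0$, then $n^{2/3}\big(\frac{\lambda_k(A)}{s\sqrt n}-2\big)\Rightarrow TW_{1,k_*}$.
\item[(ii)] If $0<c<\infty$, then $\frac{\lambda_k(A)}{s\sqrt n}\Rightarrow f(\zeta_{k_*}^{4,c}/s)$.
\item[(iii)] If $a$ has positive mean and $0<c'<\infty$, then $\lambda_k(A)/n\Rightarrow\operatorname{median}(\zeta_k^{2,c'},m,\zeta_{k-1}^{2,c'})$.
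\item[(iv)] In the remaining cases, $\lambda_k(A)/x_n\Rightarrow\zeta_{k_*}^{\alpha,1}$.
\end{enumerate}
\end{theorem}

Third, convergence along the whole sequence is essential. As for maxima (Green~\cite{Gr}), there is no restriction on subsequential limits.

\begin{theorem}\label{th3}
There is a symmetric $a$, with $\E[a^2]=1$ and $\E|a|^q<\infty$ for all $0<q<4$, such that every probability measure on $\mathbb{R}$ is the limit of an affine normalization of $\lambda_1(A_n)$ along some subsequence.
\end{theorem}

Fourth, the difficulty in proving necessity is that, for an irregular tail, $\lambda_1(A)$ need not be governed by the largest entry. At some scales the biggest entries may form a sparse random graph whose norm depends on its degrees. The proof never describes those scales. It starts from scales at which $T$ peaks relative to a power, a variant of the P\'olya peaks of regular variation theory \cite{BGT}. At such a scale the limit law can be computed for all matrix sizes $\lceil tn\rceil$ at once. These laws must be affine images of one another, which forces $T$ to be locally a power. The power behavior then makes the next dyadic scale equally good, and regularity spreads to all scales.

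Subsections~\ref{known} and \ref{decomp} collect the cited results and set up a decomposition of the matrix. Section~\ref{scale} computes the limit law at a good scale. Section~\ref{nec} proves necessity in Theorems~\ref{th1} and \ref{th2}, and Section~\ref{suff} proves sufficiency and Theorem~\ref{th3}.

\subsection{Notation and Known Results}\label{known}

An event holds \textit{with high probability} if its probability tends to one. Let $u=n^{-1/2}(1,\dots,1)^T$. For a symmetric matrix $Q$, let $N(Q,z)$ be the number of eigenvalues greater than $z$. Let $\Delta(Q)$ be the Kolmogorov distance between its empirical spectral distribution and the semicircle law on $[-2,2]$. Put
\[\psi_j(r)=e^{-r}\sum_{0\le i<j}\frac{r^i}{i!},\qquad\psi_0=0.\]
For $j\ge1$, $\psi_j$ decreases strictly from $1$ to $0$ on $[0,\infty)$. Two laws have the same \textit{type} if one is the image of the other under an increasing affine map.

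Besides standard matrix inequalities and basic facts on regular variation, four results are used. In the first three, $W=(w_{ij})$ is an $n\times n$ symmetric matrix whose entries on and above the diagonal are i.i.d. and centered, with a law that may depend on $n$. The constants $C,\delta>0$ are fixed.
\begin{itemize}
\item[(R1)] (Vu~\cite{V}; Bai and Silverstein~\cite[Theorem 2.9]{BS}.) If $|w_{11}|\le Cn^{-\delta}$ and $n\E[w_{11}^2]\to\sigma^2<\infty$, then $\|W\|\le2\sigma+o_p(1)$. Moreover, the empirical spectral distribution converges in probability to the semicircle law on $[-2\sigma,2\sigma]$, a point mass if $\sigma=0$.
\item[(R2)] (Lee and Yin~\cite[Theorem 1.2]{LY}.) If $\sqrt n\,w_{11}$ has a fixed law with variance one and tail $o(x^{-4})$, then $n^{2/3}(\lambda_k(W)-2)\Rightarrow TW_{1,k}$ for each fixed $k$.
\item[(R3)] (Lee and Yin~\cite[Theorem 3.6]{LY}.) Suppose $\E[w_{11}^2]=1/n$, $\E|w_{11}|^3\le Cn^{-3/2}$, $\E[w_{11}^4]\le Cn^{-2}\log n$ and $|w_{11}|\le Cn^{-\delta}$. Then for every $\epsilon>0$ and large $n$, $\Prob(\Delta(W)>n^{\epsilon-1})\le n^{-10}$.
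\item[(R4)] (Convergence of types; see \cite[Section 1.2]{LLR}.) If two affine normalizations of one sequence of random variables have nondegenerate limits, then these limits have the same type.
\end{itemize}
Finally, if $w$ has i.i.d. centered real coordinates and $Q=Q^T$ is a deterministic complex matrix, expanding the square gives
\begin{equation}\label{quad}
\E\big|w^TQw-\E[w_1^2]\tr Q\big|^2\le2\,\E[w_1^4]\,\|Q\|_{HS}^2.
\end{equation}

\subsection{A Matrix Decomposition}\label{decomp}

Let $n\to\infty$ along some sequence. Let $H=(h_{ij})$ be symmetric, with $(h_{ij})_{i\le j}$ independent copies of a variable $h$ that depends on $n$. Later $H$ will be a multiple of $A$. Assume:
\begin{itemize}
\item[(H1)] $n^2\Prob(|h|>y)\le Ky^{-5}$ for $0<y\le1$. Also $n^2\Prob(|h|>y)\to\tau(y)$ at the continuity points of a nonincreasing right-continuous function $\tau:(0,\infty)\to[0,\infty)$.
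\item[(H2)] $n\Var(h\chi_{|h|\le1})\to\sigma^2\in[0,\infty)$.
\item[(H3)] $(n\E[h\chi_{|h|\le1}])_+\to\theta\in[0,\infty]$, with $\theta\in\{0,\infty\}$ if $\sigma>0$.
\end{itemize}
It is not assumed that $\tau(\infty)=0$, and $n\E[h\chi_{|h|\le1}]$ may tend to $-\infty$.

The following resampling is in the spirit of \cite{LY,Ag,H}. Put $\rho=n^{-1/20}$ and $\pi_n=\Prob(|h|>\rho)\le Kn^{-7/4}$. Realize the entries as
\[h_{ij}=(1-\xi_{ij})S_{ij}+\xi_{ij}L_{ij},\]
where the variables on the right are independent for $i\le j$. Here $\xi_{ij}$ is Bernoulli with parameter $\pi_n$, and $S_{ij}$, $L_{ij}$ have the law of $h$ conditioned on $|h|\le\rho$, $|h|>\rho$, respectively. Outside an event of probability at most $n\pi_n+n^3\pi_n^2=o(1)$, the graph $\{ij:\xi_{ij}=1\}$ is a matching without loops.

Fix $\delta\in(0,1)$, take $n$ so large that $\rho<\delta$, and let $B=(h_{ij}\chi_{|h_{ij}|>\delta})$. Then $B$ is independent of $S=(S_{ij})$, and by (H1) it has $O_p(1)$ nonzero entries. The matrix $H-S-B$ is supported on the matching. Hence, with high probability,
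\begin{equation}\label{approx}
\|H-S-B\|\le2\delta,
\end{equation}
and the nonzero eigenvalues of $B$ are the numbers $\pm|h_{ij}|$ with $i<j$ and $|h_{ij}|>\delta$.

Write
\[S=W+\theta_nuu^T,\qquad\theta_n=n\E[S_{11}].\]
The variables $S_{11}$ and $h_{11}\chi_{|h_{11}|\le1}$ differ by at most $2$, and only with probability at most $\pi_n=o(1/n)$. Therefore the entries of $W$ are centered and satisfy
\begin{equation}\label{Wmom}
|w_{11}|\le2\rho,\qquad n\E[w_{11}^2]\to\sigma^2,\qquad(\theta_n)_+\to\theta.
\end{equation}
In particular, (R1) applies to $W$.

\section{Eigenvalues at a Given Scale}\label{scale}

For $z>2\sigma$, let $y(z)=\frac12(z+\sqrt{z^2-4\sigma^2})$. This is the solution $y>\sigma$ of $y+\sigma^2/y=z$.

\begin{proposition}\label{prop}
Assume (H1)--(H3) and fix $k\ge1$. For all but countably many $z$,
\begin{equation}\label{F}
\Prob(\lambda_k(H)\le z)\to F(z):=\begin{cases}0,&z<2\sigma\\ \psi_{k-\chi_{z<\theta}}\big(\tau(y(z))/2\big),&z>2\sigma\end{cases}.
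\end{equation}
\end{proposition}

We define $F(2\sigma)$ by right continuity. In this section,
\begin{itemize}
\item \ref{small} controls the resolvent of $S$;
\item \ref{big} adds $B$ and proves Proposition~\ref{prop};
\item \ref{adm} identifies scales at which the proposition applies to $A$.
\end{itemize}

\subsection{The Small Entries}\label{small}

\begin{lemma}\label{res}
Fix $z>2\sigma$ with $z\ne\theta$. With high probability, $N(S,z)=\chi_{z<\theta}$ and $R=(z-S)^{-1}$ exists. Moreover, $R_{11}\to1/y(z)$ and $R_{12}\to0$ in probability.
\end{lemma}

\begin{proof}
By interlacing and Weyl's inequalities,
\[\lambda_2(S)\le\|W\|,\qquad\theta_n-\|W\|\le\lambda_1(S)\le(\theta_n)_++\|W\|.\]
If $\theta=0$, then $\lambda_1(S)\le2\sigma+o_p(1)$. Otherwise $\theta=\infty$ or $\sigma=0$, and $\lambda_1(S)\to\theta$ in probability. This proves the first claim. It also shows that, for some constant $C$, the event
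\[\Omega=\{\|R\|\le C,\ \|R^0\|\le C\},\qquad R^0=(z-W)^{-1},\]
holds with high probability.

On $\Omega$ we have $\sum_{i,j}R_{ij}^2\le C^2n$. Since $R-R^0$ has rank at most one, also $\sum_i|R_{ii}-R^0_{ii}|\le2C$. The law of $W$ and the event $\Omega$ are invariant under permutations of the indices. Thus
\[\E[R_{12}^2\chi_\Omega]\le\frac{C^2}{n-1},\qquad\E[|R_{11}-R_{11}^0|\chi_\Omega]\le\frac{2C}n.\]

It remains to treat $R^0_{11}$. Let $W'$ be $W$ without its first row and column, and let $w=(w_{1j})_{j>1}$. Then
\[1/R^0_{11}=z-w_{11}-w^T(z-W')^{-1}w.\]
By (R1), $\|(z-W')^{-1}\|$ is bounded by a constant with high probability. Also $n^{-1}\tr(z-W')^{-1}$ converges in probability to the Stieltjes transform of the limiting semicircle law, which equals $1/y(z)$. Apply (\ref{quad}) conditionally on $W'$, and note that $n\E[w_{11}^4]=O(\rho^2)$ by (\ref{Wmom}). This gives $1/R^0_{11}\to z-\sigma^2/y(z)=y(z)$ in probability.
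\end{proof}

\subsection{The Big Entries}\label{big}

\begin{proof}[Proof of Proposition~\ref{prop}]
Suppose first that $z<2\sigma$, and choose $\delta$ with $z+2\delta<2\sigma$. By (R1), a positive fraction of the eigenvalues of $W$ exceed $z+2\delta$ with high probability. Since $S+B-W$ has rank $O_p(1)$, (\ref{approx}) gives $N(H,z)\to\infty$ in probability.

Now let $z>2\sigma$, $z\ne\theta$ and $y=y(z)>2\delta$. We use the usual finite-dimensional reduction for low-rank perturbations (see, e.g., \cite{CDF}), in a form that needs no bound on $\|B\|$. Let $I$ index the nonzero rows of $B$, and let $B_I$, $\Gamma$ be the $I\times I$ blocks of $B$, $R$. The set $I$ is independent of $S$ and has size $O_p(1)$. Lemma~\ref{res} and permutation invariance therefore show that $\Gamma$ is positive definite with high probability, and that
\begin{equation}\label{Gamma}
\|\Gamma^{-1}-y\,\mathrm{Id}\|\to0\quad\text{in probability}.
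\end{equation}

The $I^c\times I^c$ block of $z-S$ has determinant $\det\Gamma\cdot\det(z-S)\ne0$. Its Schur complement is $\Gamma^{-1}$ in $z-S$, and $\Gamma^{-1}-B_I$ in $z-S-B$. The number of negative eigenvalues of a symmetric matrix is the sum of those of an invertible principal block and of its Schur complement. Applying this to both matrices yields
\[N(S+B,z)=N(S,z)+N(B_I-\Gamma^{-1},0).\]
Put $J(y)=|\{i<j:|h_{ij}|>y\}|$. By (\ref{Gamma}) and the description of the spectrum of $B$, with high probability
\[J(y+\delta)\le N(S+B,z)-\chi_{z<\theta}\le J(y-\delta).\]
Use this at $z\pm2\delta$, together with (\ref{approx}) and the continuity of $y(\cdot)$. For any $\epsilon\in(0,y)$, taking $\delta$ small enough gives, with high probability,
\[J(y+\epsilon)\le N(H,z)-\chi_{z<\theta}\le J(y-\epsilon).\]

At a continuity point $y'$ of $\tau$, the binomial variable $J(y')$ converges to a Poisson variable with mean $\tau(y')/2$. If $\tau$ is continuous at $y$, letting $\epsilon\to0$ shows that $N(H,z)-\chi_{z<\theta}$ converges to a Poisson variable with mean $\tau(y)/2$. Finally, $\lambda_k(H)\le z$ if and only if $N(H,z)<k$.
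\end{proof}

\subsection{Admissible Scales}\label{adm}

Theorems~\ref{th1} and \ref{th2} are treated together. Fix $k\ge1$. Put $\kappa=2$ if $k=1$ and $a$ has positive mean, and $\kappa=4$ otherwise. In this subsection and in Section~\ref{nec}, assume
\begin{equation}\label{heavy}
\limsup_{x\to\infty}x^\kappa T(x)>0.
\end{equation}
Then $T>0$ everywhere, and $p:=\sup\{q\ge0:\E|a|^q<\infty\}\le\kappa$. Define
\[\beta=\begin{cases}1+p/2,&p<2\\p+1,&p\ge2\end{cases},\qquad D(x)=\sup_{0<y\le1}\frac{y^\beta T(yx)}{T(x)},\]
so that $p<\beta\le5$. Call a sequence $x_l\to\infty$ \textit{admissible} if
\[\sup_lD(x_l)<\infty,\qquad\liminf_lx_l^\kappa T(x_l)>0.\]
Call it \textit{convergent} if in addition
\begin{equation}\label{limits}
\frac{T(yx_l)}{T(x_l)}\to\tau(y),\qquad x_l^4T(x_l)\to c_4\in(0,\infty],\qquad x_l^2T(x_l)\to c_2\in[0,\infty].
\end{equation}
The first limit is taken at the continuity points of a nonincreasing right-continuous $\tau$. The third is required only if $a$ has positive mean. By Helly's theorem, every admissible sequence has a convergent subsequence. The function $\tau$ is finite, with $\tau\ge1$ on $(0,1)$ and $\tau\le1$ on $[1,\infty)$.

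For a convergent sequence, put
\begin{equation}\label{param}
\sigma=\begin{cases}s\,c_4^{-1/4},&c_4<\infty\\0,&c_4=\infty\end{cases},\qquad
\theta=\begin{cases}m\,c_2^{-1/2}\in[0,\infty],&a\text{ has positive mean}\\0,&\text{otherwise}\end{cases}.
\end{equation}

\begin{lemma}\label{onescale}
Let $(x_l)$ be convergent. If $c_4<\infty$, then $p>2$, so $\sigma$ is finite. Let $t>0$, and let $n_l$ be integers with $n_l^2T(x_l)\to t^2$. Then for all but countably many $z$,
\[\Prob(\lambda_k(A_{n_l})\le zx_l)\to F_t(z),\]
where $F_t$ is the function in (\ref{F}) with $(\tau,\sigma,\theta)$ replaced by $(t^2\tau,\sqrt t\,\sigma,t\theta)$.
\end{lemma}

\begin{proof}
Write $x=x_l$. Taking $y=1/x$ in the definition of $D$ gives
\begin{equation}\label{lowT}
T(x)\ge C^{-1}x^{-\beta}.
\end{equation}
If $p\le2$, then $\beta\le3$, and so $c_4=\infty$. This proves the first claim.

We check (H1)--(H3) for $H=A_{n_l}/x$. Condition (H1) holds because $D(x)$ is bounded and $\beta\le5$. If $\sigma>0$, then $x^2T(x)\to0$, so $\theta\in\{0,\infty\}$. What remains is
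\begin{equation}\label{two}
\frac{\Var(a\chi_{|a|\le x})}{x^2\sqrt{T(x)}}\to\sigma^2,\qquad\frac{(\E[a\chi_{|a|\le x}])_+}{x\sqrt{T(x)}}\to\theta.
\end{equation}

Suppose $r\in\{1,2\}$ and $\beta<2r$. Choose $\gamma\in(1/2,1]$ with $\beta\gamma<r$. For $0<v\le x$,
\[T(v)\le\min\big(1,CT(x)(x/v)^\beta\big)\le\big(CT(x)(x/v)^\beta\big)^\gamma.\]
Consequently,
\begin{equation}\label{trunc}
\E[|a|^r\chi_{|a|\le x}]\le\int_0^xrv^{r-1}T(v)\,dv\le C'x^rT(x)^\gamma=o\big(x^r\sqrt{T(x)}\big).
\end{equation}

If $p\le2$, then $\sigma=0$, and the first limit in (\ref{two}) is (\ref{trunc}) with $r=2$. If $p>2$, it follows from $\Var(a\chi_{|a|\le x})\to s^2<\infty$.

If $p<2$, then $\beta<2$, so $x^2T(x)\to\infty$ by (\ref{lowT}) and $\theta=0$. The second limit is then (\ref{trunc}) with $r=1$. If $p\ge2$, choose $q\in(\beta/2,p)$; note that $q>1$. By (\ref{lowT}),
\[\frac{|\E[a\chi_{|a|\le x}]-m|}{x\sqrt{T(x)}}\le\frac{x^{1-q}\,\E|a|^q}{x\sqrt{T(x)}}\le Cx^{\beta/2-q}\to0,\]
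and the second limit follows again.
\end{proof}

\section{Necessity of the Tail Conditions}\label{nec}

Suppose that $(\lambda_k(A_n)-b_n)/d_n\Rightarrow Y$ with $Y$ nonconstant. If $x^\kappa T(x)\to0$, the conditions of Theorems~\ref{th1} and \ref{th2} hold, so we may assume (\ref{heavy}). Subsection~\ref{types} shows that $T$ behaves like a power along admissible sequences. Subsection~\ref{spread} shows that every sequence tending to infinity is admissible.

\subsection{Types of Limits}\label{types}

\begin{lemma}\label{rigid}
There are $\alpha>0$, $c_4$ and (if $a$ has positive mean) $c_2$ such that every admissible sequence satisfies (\ref{limits}) with these constants and with $\tau(y)=y^{-\alpha}$. The first limit in (\ref{limits}) is locally uniform in $y>0$.
\end{lemma}

\begin{proof}
Fix a convergent sequence. It suffices to show that $\tau(y)=y^{-\alpha}$, and that $\alpha,\sigma,\theta$ are determined by $k$ and the laws of $a$ and $Y$. Indeed, $\sigma$ and $\theta$ determine $c_4$ and $c_2$ through (\ref{param}), and monotone functions that converge to a continuous limit do so locally uniformly.

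For $t>0$, apply Lemma~\ref{onescale} with $n_l=\lceil tT(x_l)^{-1/2}\rceil$. Put $j=k-1$ if $\theta=\infty$, and $j=k$ otherwise. Then $j\ge1$, because $k=1$ and a positive mean force $c_2>0$. Define
\[y_t=\begin{cases}\sqrt t\,\sigma,&\sigma>0\\t\theta,&0<\theta<\infty\\0,&\text{otherwise}\end{cases};\]
the first two cases exclude each other. By (\ref{F}),
\begin{equation}\label{Ft}
F_t\big(y+t\sigma^2/y\big)=\psi_j\big(t^2\tau(y)/2\big),\qquad y>y_t.
\end{equation}

\underline{Step 1.} \textit{No mass escapes: $\tau(\infty)=0$.}

Suppose $\tau(\infty)>0$. Then $F_t(\infty)=\psi_j(t^2\tau(\infty)/2)\in(0,1)$. Write
\[\Lambda_l:=\lambda_k(A_{n_l})/x_l=b'_l+d'_lY_l,\qquad Y_l\Rightarrow Y.\]
Assume $d_l'$ is bounded along a subsequence. Then $\Lambda_l-b_l'$ is tight along it. Since $\Lambda_l$ lies in a fixed compact set with probability bounded below, $b_l'$ is bounded too. So $\Lambda_l$ is tight, contradicting $F_t(\infty)<1$. Hence $d'_l\to\infty$.

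Let $\tilde Y_l,\tilde Y$ be independent copies of $Y_l,Y$. For fixed $\epsilon,M>0$ and large $l$,
\[\Prob(|Y_l-\tilde Y_l|\le\epsilon)\ge\Prob(|\Lambda_l|\le M)^2.\]
Letting $l\to\infty$ and then $M\to\infty$ gives $\Prob(|Y-\tilde Y|\le\epsilon)\ge F_t(\infty)^2$. As $t\to0$, the right side tends to $1$. Thus $Y$ is constant, a contradiction.

So every $F_t$ is a distribution function. By (\ref{Ft}) it is nondegenerate if $\tau(y)>0$ for some $y>y_t$, and in particular for all small $t$. For such $t$, (R4) shows that $F_t$ has the type of $Y$.

\underline{Step 2.} \textit{The function $\tau$ is continuous.}

Suppose $\tau$ jumps at $y>0$. For all small $t$, $F_t$ has an atom at $y+t\sigma^2/y$, and its left limit there is $\psi_j(t^2\tau(y-)/2)$. These numbers are distinct for distinct $t$. Yet they all belong to the countable set $\{\Prob(Y<w):w\text{ is an atom of }Y\}$, which is impossible. Hence $\tau$ is continuous, and $\tau(1)=1$.

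\underline{Step 3.} \textit{The case $\sigma=0$, $\theta\in\{0,\infty\}$.}

Here all the $F_t$ have the same type, and all have left endpoint $0$. So $F_t(z)=F_1(z/e_t)$ for some $e_t>0$, that is,
\[t^2\tau(z)=\tau(z/e_t),\qquad z>0.\]
Since $\tau$ is monotone and nonconstant, it is not invariant under any nontrivial dilation. Thus $e_t$ is unique, and $e_{tt'}=e_te_{t'}$. Taking $z=1$ shows that $e_t>1$ for $t>1$. Therefore $e_t=t^{2/\alpha}$ for some $\alpha>0$, and $\tau(1/e_t)=t^2$ gives $\tau(y)=y^{-\alpha}$.

In this case $Y$ has no atom, and its type is that of $z\mapsto\psi_j(z^{-\alpha}/2)$. This type determines $\alpha$ and $j$. Indeed, suppose $\psi_j(z^{-\alpha}/2)=\psi_{j'}(Cz^{-\alpha'})$ for all $z>0$. Letting $z\to0$ and using $\log\psi_j(r)\sim-r$ as $r\to\infty$ gives $\alpha'=\alpha$ and $C=1/2$, whence $j'=j$. Finally, $j$ determines $\theta$.

\underline{Step 4.} \textit{The cases $\sigma>0$ and $0<\theta<\infty$.}

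Let $t$ satisfy $\tau(y_t)>0$. Then $F_t$ has an atom at $y_t+t\sigma^2/y_t$. If $\sigma>0$, this is its left endpoint. Otherwise $F_t$ jumps there from $\psi_{k-1}(r)$ to $\psi_k(r)$, where $r=t^2\tau(y_t)/2>0$. By Step 2, $F_t$ has no atom further to the right.

The value of a distribution function at its rightmost atom depends only on its type. Hence $Y$ has a rightmost atom $w$, and
\[\psi_j\big(t^2\tau(y_t)/2\big)=\Prob(Y\le w).\]
So $t^2\tau(y_t)$ is a positive constant on the set where it does not vanish. By continuity it is constant on $(0,\infty)$. Since $\tau(1)=1$, we obtain
\[\begin{array}{lll}
\tau(y)=y^{-4},&\Prob(Y\le w)=\psi_j(\sigma^{-4}/2)&\text{if }\sigma>0,\\[2pt]
\tau(y)=y^{-2},&\Prob(Y\le w)=\psi_k(\theta^{-2}/2)&\text{if }0<\theta<\infty.
\end{array}\]

\underline{Step 5.} \textit{The parameters do not depend on the sequence.}

If $Y$ has no atom, Step 3 applies and determines $\alpha,\sigma,\theta$. If $Y$ has an atom, Step 4 applies, and there are two possibilities.

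If $p>2$, then $x^2T(x)\to0$. So $\theta\in\{0,\infty\}$ and $j$ are fixed by the law of $a$. Then $\sigma>0$ and $\alpha=4$, and $\Prob(Y\le w)$ determines $\sigma$.

If $p\le2$, then $\sigma=0$ by Lemma~\ref{onescale}. Then $\alpha=2$, and $\Prob(Y\le w)$ determines $\theta$.
\end{proof}

\subsection{From One Scale to All Scales}\label{spread}

We first construct an admissible sequence. Fix $\beta'\in(p,\beta)$. By the definition of $p$, $\limsup_{x\to\infty}x^{\beta'}T(x)=\infty$. If $\beta'\le\kappa$, choose $z_l\to\infty$ with $z_l^{\beta'}T(z_l)\to\infty$. If $\beta'>\kappa$, use (\ref{heavy}) to choose $z_l\to\infty$ with $z_l^\kappa T(z_l)$ bounded away from zero; then again $z_l^{\beta'}T(z_l)\to\infty$. Pick $x_l\in(0,z_l]$ with
\[x_l^{\beta'}T(x_l)\ge\frac12\sup_{0<v\le z_l}v^{\beta'}T(v).\]
Then $x_l\to\infty$, and
\begin{equation}\label{peak}
T(yx_l)\le2y^{-\beta'}T(x_l),\qquad0<y\le1.
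\end{equation}
In particular $D(x_l)\le2$. If $\beta'\le\kappa$, then $x_l^\kappa T(x_l)\to\infty$. If $\beta'>\kappa$, then
\[x_l^\kappa T(x_l)\ge\tfrac12x_l^{\kappa-\beta'}z_l^{\beta'}T(z_l)\ge\tfrac12z_l^\kappa T(z_l).\]
So $(x_l)$ is admissible. Lemma~\ref{rigid} and (\ref{peak}) now give
\[\alpha\le\beta'<\beta,\qquad c_\kappa>0.\]

Consider the set
\[\mathcal G=\big\{x>0:\ D(x)\le2,\ x^\kappa T(x)\ge\tfrac12\min(c_\kappa,1)\big\}.\]
It contains $x_l$ for large $l$, so it is unbounded.

We claim that $2x\in\mathcal G$ for all sufficiently large $x\in\mathcal G$. Otherwise there are $v_l\in\mathcal G$ with $v_l\to\infty$ and $2v_l\notin\mathcal G$. The sequence $(v_l)$ is admissible, so Lemma~\ref{rigid} applies to it. Since
\[D(2v_l)=\frac{T(v_l)}{2^\beta T(2v_l)}\max\Big(D(v_l),\ \sup_{1\le y\le2}\frac{y^\beta T(yv_l)}{T(v_l)}\Big),\]
we get
\[\limsup_lD(2v_l)\le\max(2^{1+\alpha-\beta},1)<2.\]
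Moreover $T(2v_l)/T(v_l)\to2^{-\alpha}$, so $(2v_l)$ is admissible as well. Lemma~\ref{rigid} then gives $(2v_l)^\kappa T(2v_l)\to c_\kappa$. Thus $2v_l\in\mathcal G$ for large $l$, a contradiction.

Hence there is $x_*$ with $2^ix_*\in\mathcal G$ for all $i\ge0$. Every $x\ge x_*$ lies in $[v/2,v]$ for some $v\in\mathcal G$. By the monotonicity of $T$,
\[D(x)\le2^\beta D(v)\le2^{\beta+1},\qquad x^\kappa T(x)\ge2^{-\kappa}v^\kappa T(v).\]
So every sequence tending to infinity is admissible. By Lemma~\ref{rigid}, $T$ is regularly varying with index $-\alpha<0$ and $x^4T(x)$ has a limit. If $a$ has positive mean, $x^2T(x)$ has a limit too. This proves necessity in Theorems~\ref{th1} and \ref{th2}.

\section{Limiting Distributions}\label{suff}

This section proves the stated convergences, all of which have nondegenerate limits. Subsection~\ref{pois} covers $c>0$, and Subsections~\ref{tw} and \ref{gauss} cover $c=0$. Subsection~\ref{subseq} proves Theorem~\ref{th3}.

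\subsection{Heavy and Critical Tails}\label{pois}

Assume the conditions of Theorem~\ref{th1} or \ref{th2} with $c>0$. Then $T$ is regularly varying with index $-\alpha$, where $\alpha=\kappa$ if $c<\infty$, and $p=\alpha$. The function $x^\beta T(x)$ is locally bounded and regularly varying with positive index. Hence $D(x)\to1$, by \cite[Theorem 1.5.3]{BGT}.

Any sequence with $n^2T(x_n)\to1$ is therefore convergent, with $\tau(y)=y^{-\alpha}$. By Lemma~\ref{onescale}, $\lambda_k(A)/x_n$ converges in law to $F_1$. Let $j=k-\chi_{\theta=\infty}$, which is $k_*$ when $k\ge2$. Since $\Prob(\zeta_j^{\alpha,1}\le y)=\psi_j(y^{-\alpha}/2)$, the limit can be read off.

\underline{Case 1:} $\sigma>0$. Take $x_n=c^{1/4}\sqrt n$, so that $\sigma x_n=s\sqrt n$. Then $F_1$ is the law of $\sigma f(\zeta_j^{4,1}/\sigma)$, and $\zeta_j^{4,1}/\sigma$ has the law of $\zeta_j^{4,c}/s$. This is part (ii) of both theorems.

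\underline{Case 2:} $0<\theta<\infty$. Take $x_n=n\sqrt{c_2}$, so that $\theta x_n=nm$. Then $F_1$ is the law of $\max(\theta,\zeta_1^{2,1})$ if $k=1$, and of $\operatorname{median}(\zeta_k^{2,1},\theta,\zeta_{k-1}^{2,1})$ if $k\ge2$. This gives Theorem~\ref{th1}(iv) and Theorem~\ref{th2}(iii).

\underline{Case 3:} $\sigma=0$ and $\theta\in\{0,\infty\}$. Then $F_1$ is the law of $\zeta_j^{\alpha,1}$. This gives Theorem~\ref{th1}(v) and Theorem~\ref{th2}(iv).

\subsection{The Tracy-Widom Case}\label{tw}

Assume $x^4T(x)\to0$, and rescale so that $s=1$. Put $W=n^{-1/2}(a_{ij}-m)$, so that $A/\sqrt n=W+m\sqrt n\,uu^T$. By (R2), part (i) of both theorems follows once we show that, for each fixed $j$,
\begin{equation}\label{stick}
\lambda_{j+\chi_{m>0}}(A/\sqrt n)=\lambda_j(W)+o_p(n^{-2/3}).
\end{equation}
Such sticking is familiar from adjacency matrices of random graphs \cite{EKYY}. Under the present tail condition, we deduce it from a weak bound on the overlap of $u$ with the edge eigenvectors.

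Let $b=a-m$, whose tail is also $o(x^{-4})$. For a level $L$, the variable $b\chi_{|b|\le L}$ has mean $O(L^{-3})$ and variance $1-O(L^{-2})$. Let $V$ be obtained by truncating each $a_{ij}-m$ at $L=\sqrt n$, centering, and scaling to variance $1/n$. With high probability no entry is truncated. Also $\|W\|\le2+o_p(1)$, by (R2) applied to $\pm W$. Hence
\begin{equation}\label{WV}
\|W-V\|=O_p(1/n).
\end{equation}

\begin{lemma}\label{overlap}
Let $\eta=n^{-1/2}$, and let $P$ be the spectral projection of $V$ for $[2-\eta,2+\eta]$. Then $\E\|Pu\|^2\le Cn^{-3/4}\log n$.
\end{lemma}

\begin{proof}
Define $V'$ like $V$, but with $L=n^{1/2-\delta}$ and $\delta=1/40$. Both matrices satisfy the moment bounds in (R3), and $V'$ also satisfies the bound on the size of the entries. For a suitable $r=1+O(n^{2\delta-1})$, the matrix $V-rV'$ has rank at most $2J+1$. Here $J$ counts the pairs $i\le i'$ with $|a_{ii'}-m|>n^{1/2-\delta}$, so $\E[J^2]\le Cn^{8\delta}$. The rank inequality gives
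\[\Delta(V)\le\Delta(V')+C|r-1|+(2J+1)/n.\]
Thus $\E[\Delta(V)^2]\le Cn^{-9/5}$ by (R3).

Let $z=2+\mathrm{i}\eta$ and $G=(V-z)^{-1}$. Let $g$ be the integral of $(x-z)^{-1}$ against the semicircle law. Then $z+g=-1/g$, $|g|\le1$ and $\im g\le Cn^{-1/4}$. Let $G^{(i)}$ be the resolvent of $V$ with row and column $i$ removed, and put $g_i=n^{-1}\tr G^{(i)}$. Integration by parts and interlacing give $|g_i-g|\le C(\Delta(V)+1/n)/\eta$. Therefore
\begin{equation}\label{gi}
\E|g_i-g|^2\le Cn^{-4/5},\qquad\E[\im g_i]\le Cn^{-1/4}.
\end{equation}

Let $v_i$ and $u^{(i)}$ be the $i$-th column of $V$ and the vector $u$, with coordinate $i$ removed. The Schur complement formulas read
\[\frac1{G_{ii}}=\frac1g-Z_i,\qquad(Gu)_i=G_{ii}\big(u_i-v_i^TG^{(i)}u^{(i)}\big),\]
where $Z_i=v_i^TG^{(i)}v_i-g-V_{ii}$. Since $\|G^{(i)}\|_{HS}^2=n\im g_i/\eta$, (\ref{quad}) and (\ref{gi}) yield
\[\Psi^2:=\E|Z_i|^2\le C\Big(\frac{\log n}{n\eta}\,n^{-1/4}+n^{-4/5}+\frac1n\Big)\le Cn^{-3/4}\log n.\]
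The two Schur formulas combine into
\[(1/g-Z_i)(Gu)_i=u_i-v_i^TG^{(i)}u^{(i)},\]
and the last term has mean zero. Multiply by $u_i$, sum over $i$, and take expectations:
\[\E[u^TGu]=g\Big(1+\E\sum_iu_iZ_i(Gu)_i\Big).\]

Put $q=\eta\,\E[\im u^TGu]=\eta^2\,\E\|Gu\|^2$. By the Cauchy-Schwarz inequality, $q\le\eta\im g+\Psi\sqrt q$. Hence $q\le2\eta\im g+\Psi^2\le Cn^{-3/4}\log n$. The lemma follows because $\|Pu\|^2\le2\eta^2\|Gu\|^2$.
\end{proof}

Let $\mathcal E$ be the span of the top $j$ eigenvectors of $V$, and let $\epsilon$ be the length of the projection of $u$ on $\mathcal E$. By (R2) and (\ref{WV}), the top $j$ eigenvalues of $V$ lie in $[2-\eta,2+\eta]$ with high probability. Lemma~\ref{overlap} then gives $\epsilon^2=o_p(n^{-2/3})$.

Put $\lambda=\lambda_j(V)$, $Q=V-\lambda$ and $X=V+m\sqrt n\,uu^T$. With high probability, $\|Q\|\le5$ and $\epsilon^2\le1/2$. For $w\in\mathcal E$ and $t\in\mathbb{R}$, let
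\[y=w+t'u,\qquad t'=t-u^Tw.\]
Then $u^Ty=t$ and $\|y\|^2\ge\|w\|^2/2+t^2$, so the map $(w,t)\mapsto y$ is injective. The matrix $Q$ preserves $\mathcal E$ and is nonnegative on it. Using $|t'|\le|t|+\epsilon\|w\|$,
\[y^T(X-\lambda)y\ge-10|t'|\epsilon\|w\|-5t'^2+m\sqrt n\,t^2\ge-25\epsilon^2\|w\|^2+(m\sqrt n-20)t^2.\]

If $m\le0$, take $t=0$. If $m>0$ and $n$ is large, allow all $t$. In either case $y^TXy\ge(\lambda-50\epsilon^2)\|y\|^2$ on a subspace of dimension $j+\chi_{m>0}$. The min-max principle and interlacing give
\[\lambda-50\epsilon^2\le\lambda_{j+\chi_{m>0}}(X)\le\lambda.\]
Together with (\ref{WV}), this proves (\ref{stick}).

\subsection{The Gaussian Case}\label{gauss}

Assume $m>0$ and $x^2T(x)\to0$. We follow the expansion of \cite{FK}, with estimates that allow infinite variance. Put $m_n=\E[a\chi_{|a|\le n}]$, and let $W$ now have entries $w_{ij}=a_{ij}\chi_{|a_{ij}|\le n}-m_n$. Integrating the tail gives
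\begin{equation}\label{gm}
m_n=m+o(1/n),\qquad s_n^2=O(\log n),\qquad\E[w_{11}^4]=o(n^2).
\end{equation}
Also $\liminf s_n>0$, since $a$ is nonconstant. Because $n^2T(n)\to0$, with high probability $A=W+nm_nuu^T$. Write $q_r=u^TW^ru$.

The expectations of $\tr W^4$ and $nq_4$ are sums over walks of length four. A walk contributes only if it uses one edge four times or two edges twice each. So both expectations are at most $C(n^2\E[w_{11}^4]+n^3s_n^4)=o(n^4)$. Hence
\[\|W\|=o_p(n),\qquad q_4=o_p(n^3).\]

Next, $q_2=n^{-1}\sum_{i,j,l}w_{ij}w_{jl}$. The terms with $i=l$ contribute mean $ns_n^2$ and variance at most $2\E[w_{11}^4]=o(n^2)$. The other terms contribute mean zero and variance $O(ns_n^4)$. Thus
\[q_2=ns_n^2+o_p(n).\]

Finally, $q_1=n^{-1}\sum_{i,j}w_{ij}$ is a sum of independent centered variables, with total variance $(2-1/n)s_n^2$. Their fourth moments add up to $O(n^{-2}\E[w_{11}^4])=o(1)$. By Lyapunov's theorem, $q_1/s_n\Rightarrow N(0,2)$.

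By Weyl's inequality, $\lambda:=\lambda_1(A)=nm_n+o_p(n)$, which exceeds $\|W\|$ with high probability. The eigenvalue equation is then $1=nm_n\,u^T(\lambda-W)^{-1}u$. Expanding the resolvent,
\begin{equation}\label{sec}
\lambda=nm_n\Big(1+\frac{q_1}\lambda+\frac{q_2+e}{\lambda^2}\Big),\qquad e=(Wu)^T(\lambda-W)^{-1}W^2u,
\end{equation}
where
\[|e|\le\frac{\sqrt{q_2q_4}}{\lambda-\|W\|}=o_p(ns_n).\]
A first use of (\ref{sec}) gives $\lambda-nm_n=O_p(s_n^2)$, so $nm_n/\lambda=1+O_p(n^{-1}\log n)$. Substituting this back and using (\ref{gm}) yields
\[\lambda=nm+q_1+s_n^2/m+o_p(s_n).\]
This is Theorem~\ref{th1}(iii), and the proofs of Theorems~\ref{th1} and \ref{th2} are complete.

\subsection{Subsequences}\label{subseq}

\begin{proof}[Proof of Theorem~\ref{th3}]
Choose finitely supported probability measures $(\nu_l)_{l\ge1}$ such that every probability measure on $\mathbb{R}$ is the weak limit of a subsequence. Translate $\nu_l$ so that its smallest atom is $0$, and let $\Phi_l$ be the resulting distribution function. Let $\omega_l$ be the finite measure on $(0,\infty)$ with
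\[\omega_l((y,\infty))=-2\log\Phi_l(y),\qquad y\ge0.\]

Integers $1=n_0<n_1<\cdots$ will be chosen inductively. Put $x_l=l\sqrt{n_l}$, and let $\omega'_l$ be the image of $n_l^{-2}\omega_l$ under $y\mapsto x_ly$. Since $\int y^q\,d\omega_l'=l^qn_l^{q/2-2}\int y^q\,d\omega_l$, taking $n_l$ large ensures
\begin{equation}\label{om}
\int y^q\,d\omega'_l\le2^{-l}n_{l-1}^{-2},\qquad0\le q\le4-1/l.
\end{equation}
Let $a$ be symmetric, with $|a|$ distributed as $\sum_l\omega_l'$ plus the remaining mass at $0$. Then $0<\E[a^2]\le1$, and all moments of order less than four are finite. Say that an entry has class $l$ if it is drawn from $\omega'_l$. By (\ref{om}) with $q=0$, the matrix $A_{n_l}$ has an entry of class greater than $l$ with probability at most $2^{-l}$.

Keep $l$ and $n_1,\dots,n_{l-1}$ fixed, and let $n_l\to\infty$. The entries of class less than $l$ form a matrix with a fixed bounded symmetric entry law of variance at most one. By (R1), its norm is at most $3\sqrt{n_l}=3x_l/l$ with high probability. The entries of class $l$ form a matching without loops with high probability. The top eigenvalue of their matrix is then its largest absolute entry $M$, and for $y\ge0$,
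\[\Prob(M\le yx_l)=\big(1-n_l^{-2}\omega_l((y,\infty))\big)^{n_l(n_l+1)/2}\to\Phi_l(y).\]

So $n_l$ can be chosen so large that the L\'evy distance between the law of $\lambda_1(A_{n_l})/x_l$ and $\Phi_l$ is at most $4/l+2^{-l}$, whatever the later choices. After undoing the translations, every subsequential limit of $(\nu_l)$ is a limit of normalized largest eigenvalues. Rescaling $a$ to variance one finishes the proof.
\end{proof}

\end{document}
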